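# THE EQUIVALENCE PROBLEM FOR KNOTS AND LINKS LIES IN NP AND CO-NP

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

By the work of Haken, Hemion and Matveev (see [28]), one can decide whether two diagrams represent the same link. The published bounds on the running time are enormous. The bound of Coward and Lackenby [8] on Reidemeister moves is a tower of exponentials of exponential height. Kuperberg's analysis [23] of the homeomorphism problem gives a tower of fixed but unspecified height. More is known when one of the two links is fixed. Unknot recognition lies in NP [13] and in co-NP [25]. Lackenby [26] has recently shown that recognising any fixed link lies in NP, with a polynomial that depends on the link.

In the other direction, Lackenby [24] proved that the sublink problem is NP-hard, and that graph isomorphism reduces to the homeomorphism problem for closed 3-manifolds. Other problems on links have since been shown to be NP-hard [10, 22]. He singled out the equivalence problem for knots and links as the main case in which no conditional lower bound was known. The purpose of this article is to show that it is not NP-hard, unless NP = co-NP.

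**The equivalence problem for links**

Here one is given diagrams of two links in the 3-sphere, and one asks whether the links are ambient isotopic. The components may be oriented, or ordered, or neither.

**Theorem 1.1.** *The equivalence problem for links lies in NP ∩ co-NP.*

So two inequivalent knots can always be distinguished by a proof of polynomial length. Chirality and invertibility of knots also lie in NP ∩ co-NP. Since this class is closed under polynomial-time Turing reductions, we obtain the following.

**Corollary 1.2.** *The equivalence problem for links can be solved in polynomial space, and in time $2^{p(n)}$ for inputs of size $n$, where $p$ is a polynomial. It is not NP-hard, even under Turing reductions, unless NP = co-NP. If graph isomorphism reduces to it, then graph isomorphism lies in co-NP.*

**Certifying a hyperbolic structure**

The main step is the following theorem.

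**Theorem 1.3.** *Let $M$ be a hyperbolic JSJ piece of the exterior of a non-split link with at most $n$ crossings, given by a triangulation of size polynomial in $n$. Then $M$ has a certificate of hyperbolicity that can be verified in polynomial time. From any two accepted certificates, for $M$ and $M'$, one can list in deterministic polynomial time all the maps $H_1(\partial M)\to H_1(\partial M')$ that are induced by orientation-preserving homeomorphisms.*

The certificate contains an approximate atlas for a hyperbolic manifold $N$, and a compressed homomorphism $\pi_1M\to\pi_1N$. The difficulty is to certify that this homomorphism is injective. We cut $M$ into balls in seven rounds, and then rebuild it, using an auxiliary hyperbolic manifold at each stage.

Several ideas are borrowed. Bounding area by presentation length is due to Cooper [7], White, and Agol and Liu [2]. Kuperberg [23] and Scull [33] used real algebraic geometry to bound hyperbolic structures. Our compression arguments adapt those of Plandowski and Rytter [30] and of Holt, Lohrey and Schleimer [14]. Hierarchies of bounded length go back to Jaco [17], and the reflection trick is Thurston's. Our use of parallelity bundles follows Lackenby [25]. The idea of controlling the genus of a hierarchy by Seifert's algorithm comes from his announced quasi-polynomial algorithm for unknot recognition.

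**Unresolved issues**

We do not know whether the equivalence problem lies in P. We obtain no polynomial bound on Reidemeister moves. The proof does not apply to general 3-manifolds, because Proposition 4.3 uses the embedding in the 3-sphere.

**Conventions**

Throughout, $n$ is the size of the input and $C$ denotes a universal constant. A quantity is *polynomial* if its modulus is at most $p(n)$, and *exponential* if its modulus is at most $2^{p(n)}$, for a polynomial $p$. In each statement, the polynomials in the conclusion depend only on those in the hypotheses. Statements are composed only to bounded depth. All 3-manifolds are oriented, and surfaces in them are two-sided and properly embedded.

## 2. Short words in hyperbolic 3-manifold groups

A *program* is a list of words, each of which is a letter, the inverse of an earlier word, or the product of two earlier words. A word is *short* if it occurs in a program of polynomial length. A group element is *short* if some short word represents it. We use three known facts.

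* **(S1)** Equality of short words in a free product of copies of $\mathbb Z$ and $\mathbb Z^2$ can be tested in polynomial time [27]. (All these groups embed in $\mathbb Z^2*\mathbb Z$.)
* **(S2)** If programs may also take subwords of earlier words, then the same words are short (Hagenah; see [27]).
* **(S3)** Take polynomially many words of exponential length, with polynomially many marked positions. Suppose that each subword, or its inverse, has an occurrence containing a marked position. Then the words are short [21, 30].

In this section and the next, $N=\mathbb H^3/\Gamma$ has finite volume and is the interior of a compact manifold with a polynomial triangulation. Its volume is therefore polynomial. It contains no essential surface with abelian fundamental group. So every action of $\Gamma$ on a tree with abelian edge stabilisers has a fixed point.

**Lemma 2.1.** *The reciprocal of the length of any closed geodesic in $N$ is at most exponential.*

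*Proof.* A geodesic $\gamma$ of small length $\ell$ has an embedded tube of radius at least $\frac12\log(1/\ell)-C$. Agol and Liu [2, Theorem 3.2 and its proof] show the following. If this radius exceeds a linear function of the length of a presentation of a group $G$, then every homomorphism $G\to\Gamma$ factors through an amalgam $\pi_1(N-\gamma)*_{\mathbb Z^2}\mathbb Z^2$, by a map extending the Dehn filling homomorphism.

Suppose that this applies to the identity of $\Gamma$. The image of $\Gamma$ is conjugate into the lattice $\pi_1(N-\gamma)$, and so the filling homomorphism has a section. A subgroup of a lattice that is isomorphic to a lattice has finite index. So the kernel of the filling homomorphism is finite. But it contains the meridian of $\gamma$. □

**Charts**

Fix a small universal $\epsilon>0$. For a maximal abelian subgroup $P$ of $\Gamma$, let $T_P$ be the set of points moved less than $\epsilon$ by some non-trivial element of $P$. When $T_P$ is non-empty, it is a horoball or a tube, and we call its 2-neighbourhood $U_P$ a *thin chart*. By the Margulis lemma, we may assume that distinct thin charts are at distance at least 1.

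Outside the 1-neighbourhoods of the sets $T_P$, choose a maximal $\Gamma$-invariant $\epsilon/20$-separated set. The open balls of radius $\epsilon/10$ about its points are called simply *balls*. The balls and thin charts are the *charts*. They are convex, they cover $\mathbb H^3$ with bounded multiplicity, and the $\epsilon/20$-neighbourhood of any point lies in one of them. We are free to enlarge them all by a common amount of at most $\epsilon/100$.

Let $\mathcal N$ be the nerve of this cover. It is simply connected, has bounded dimension, and has polynomially many orbits of simplices. The only simplices with non-trivial stabiliser are the vertices $U_P$. Let $\mathcal B$ be the connected graph spanned by the balls. Fix a ball $B_0$ with centre $o$, and let $|g|$ be the distance in $\mathcal B$ from $B_0$ to $gB_0$.

Choose a connected set of orbit representatives for the balls, containing $B_0$. For each orbit of thin charts, choose a representative $U_{P_i}$ meeting one of these. The balls meeting $U_{P_i}$ span a connected graph with polynomially many $P_i$-orbits. So $P_i$ is generated by polynomially many elements $p$ with $|p|$ polynomial.

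Let $\mathbb F$ be the fundamental group of the graph of groups $\mathcal N^{(1)}/\Gamma$. Its elements are the edge paths from $B_0$ to its translates, up to backtracking. It is the free product of the $P_i$ and of infinite cyclic groups $\langle s\rangle$, where we may take $|s|$ polynomial. Give each $P_i$ a basis, reduced in the case of a cusp. Then $\Gamma$ is the quotient of $\mathbb F$ by one relator for each orbit of triangles. Each relator has boundedly many syllables $x$, with $|x|$ polynomial. We call this the *standard presentation*.

We record three elementary estimates.

* **(G1)** Two balls at hyperbolic distance $D$ are joined by a path in $\mathcal B$ of length at most $Ce^D$, which stays within distance $C(D+1)$ of them. To see this, push the geodesic between them out of the thin charts.
* **(G2)** Suppose that a hyperbolic surface or 3-manifold has polynomial volume, and that the reciprocal of its injectivity radius at $y$ is polynomial. Then there are two non-commuting loops at $y$ of length $O(\log n)$. Indeed, if the loops of length at most $2R$ generate an abelian group, then the $R$-ball in the corresponding cover embeds, and its volume grows exponentially with $R$.
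* **(G3)** The standard generators move $o$ a polynomial distance, and any element that does so is short. If $g$ is short, then $|g|$ is exponential. An element of $P_i$ is short exactly when its coordinates are exponential. These statements hold because the cusp tori have polynomial area and systole at least $\epsilon$, and because Lemma 2.1 and the volume bound give the tubes polynomial radius.

An edge path in $\mathcal N$ *follows* a geodesic segment if the segment can be cut into consecutive pieces lying in the successive charts. A path between balls is a sequence of *steps* from ball to ball, each either direct or through a thin chart. The $\Gamma$-orbit of a step is a *letter*. A letter through $U_{P_i}$ is specified by two edges of $\mathcal N/\Gamma$ and an element of $P_i$. Call a point *accessible* if it lies within polynomial distance of $go$ for some short $g$.

**Lemma 2.2.** *Let $y$ and $y'$ be accessible. Then every point of $[y,y']$ is accessible. If $y$ and $y'$ lie in balls, then $[y,y']$ is followed by a path whose sequence of letters is short, and in which the elements of the $P_i$ have exponential coordinates.*

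*Proof.* There is a polynomial list of segments $\sigma_1,\dots,\sigma_m=[y,y']$, each of which either has polynomial length or is the third side of a triangle whose other sides are translates of earlier ones. Since triangles are thin, $\sigma_i$ lies within $Ci$ of the broken geodesic obtained by expanding it completely. Prefixes of short words are short, and so the first claim follows. Also, $\sigma_i$ has exponential length and enters cusps only to polynomial depth. With Lemma 2.1, this bounds the coordinates of any step between balls that meet $\sigma_i$.

Choose a polynomial $R$ with $mCe^{-R}<\epsilon/20$. We construct inductively a path following $\sigma_i$, in which each piece lies at least $\epsilon/20-iCe^{-R}$ inside its chart. Outside a subsegment of length $2R$, the third side of a triangle is within $Ce^{-R}$ of an initial part of the first side or a final part of the second. So we may use a prefix of one earlier path, then polynomially many new charts, then a suffix of another. Now apply (S2). □

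**Lemma 2.3.** *Take a presentation of $\Gamma$ of polynomial length, whose generators include a basis for a subgroup representing each cusp. Then some point $o'$ is moved at most an exponential distance by every generator. If the standard generators are included, we may take $o'=o$.*

*Proof.* Consider the representations into $SL_2(\mathbb C)$ for which the cusp generators have trace $\pm2$. They form a real algebraic set, defined by polynomially many equations of bounded degree with bounded integer coefficients. By local rigidity, the conjugates of a lift of the holonomy form a connected component. Every component of such a set contains a point whose coordinates are at most doubly exponential [4]. This gives $o'$.

Now let $a$ and $b$ be non-commuting standard generators, moving both $o$ and $o'$ at most $L$. Put $d=d(o,o')$, and place $o$ and $o'$ at heights $e^{\pm d/2}$ on the vertical axis of upper half-space. The diagonal entries of $a$ and $b$ are at most $Ce^{L/2}$, and the others are at most $Ce^{(L-d)/2}$. So $[a,b]$ and its conjugates by $a$ and $b$ lie within $Ce^{CL-d/2}$ of the identity. If this quantity were small, they would commute, by the Margulis lemma. Maximal abelian subgroups are malnormal, and so $a$ and $b$ would commute. Hence $d\le C(L+1)$, which proves the last claim. □

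**Proposition 2.4.** *Consider a polynomial system of equations over $\Gamma$ with short constants. Suppose that it has a solution $h$ whose values move $o$ at most an exponential distance. Then it has a solution $h'$ in short words, with the following properties.*

1. *After substituting these words, each equation is equal in $\mathbb F$ to a product of polynomially many conjugates of relators by short words.*
2. *There is a group $\Gamma^+$, obtained by amalgamating abelian groups with $\Gamma$, and a solution in $\Gamma^+$ that is sent to $h$ and to $h'$ by two retractions $\Gamma^+\to\Gamma$.*

*Proof.* By adding unknowns, we may assume that each equation has the form $xyz=1$, possibly involving inverses, or $x=s$, where $s$ is a standard generator or 1.

*Step 1: lifting to $\mathbb F$.* A partition of unity gives an equivariant $C$-Lipschitz map $\nu\colon\mathbb H^3\to\mathcal N$ with $\nu(o)=B_0$. Represent an unknown $x$ by the path $\nu([o,h(x)o])$, which has exponential length. Represent an equation $xyz=1$ by the image of a geodesic triangle, which has area at most $C$.

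For an equation $x=s$, take a broken geodesic of polynomial length running through the charts on the edge path of $s$. Polynomially many geodesic triangles join it to $[o,so]$. Its image under $\nu$ can be coned onto the edge path within the stars of these charts. So this equation is represented by a disc of polynomial area.

Now apply the Federer–Fleming deformation in $\mathcal N/\Gamma$. In each simplex of dimension at least 3, starting in the top dimension, project radially from an interior point. By averaging, the points can be chosen so that total length and total area grow by a bounded factor. In each triangle, choose in the same way a regular value that misses the paths, whose number of preimages is at most $C$ times the area, and from which projection increases length by a bounded factor.

Each path then becomes an edge path of exponential length, and each equation becomes a loop with a van Kampen diagram of polynomial area. So each equation is equal in $\mathbb F$ to a product of polynomially many conjugates of relators. The conjugators have at most exponentially many syllables.

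*Step 2: compression.* Regard the conjugators as further unknowns. We obtain a polynomial system over $\mathbb F$, with equations $xyz=1$ and $x=a$, where $a$ is a syllable with exponential coordinates. It has a solution in reduced words with exponentially many syllables. For each equation $xyz=1$ there are literal decompositions
$$x=p\alpha q^{-1},\qquad y=q\beta r^{-1},\qquad z=r\gamma p^{-1},$$
where $\alpha,\beta,\gamma$ are either all absent, or are syllables in one factor with $\alpha+\beta+\gamma=0$. Call the positions of these syllables, and of the constants, *distinguished*.

The decompositions identify positions in the various words. This generates an equivalence relation, in which each class carries one syllable up to inversion. Any relabelling of the classes, within their factors, is again a solution provided that it fixes the constants and satisfies the equations $\alpha+\beta+\gamma=0$.

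Delete each class with no distinguished position; that is, label it 0. Polynomially many classes remain. Their labels satisfy a linear system with exponential constants, and so this system has an integer solution of exponential size. We use it to define $h'$.

Treat the remaining classes as letters. Mark the distinguished positions, and the positions next to the cuts in the above decompositions. Move any subword around using the identifications. If no copy of it contained a marked position, then the class of its first letter would consist of the first letters of these copies, and would have been deleted. So the words are short by (S3). This proves (1).

Finally, replace each factor $A$ of $\mathbb F$ by $A\times A$, and impose the standard relators on the first coordinates. This defines $\Gamma^+$. Give a class with old label $u$ and new label $u'$ the label $(u',u-u')$. This is a solution in $\Gamma^+$. The retractions $(a,b)\mapsto a+b$ and $(a,b)\mapsto a$ send it to $h$ and $h'$. □

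**Corollary 2.5.**

1. *A short word that is trivial in $\Gamma$ has a proof of triviality that can be checked in polynomial time.*
2. *For any polynomial triangulation of the compact manifold, there is an isomorphism from its edge-path group to $\Gamma$ that sends the generators to short elements.*
3. *Let $G$ have a presentation of polynomial length, and let $f\colon G\to\Gamma$ be a homomorphism. If $f$ takes short values on a subset of the generators that generates $G$, then it does so on all the generators. The same holds with $\Gamma$ replaced by the fundamental group of a polynomially triangulated orientable surface other than the torus.*

*Proof.* (1) Take the rules of the program as equations, together with an equation saying that its last word is 1. The proof is the list of identities in Proposition 2.4(1), and is checked by (S1). Note that such a proof is valid in any quotient of a free product of copies of $\mathbb Z$ and $\mathbb Z^2$ by the relators that it uses.

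(2) Apply Lemma 2.3. The generators do not all preserve one thin chart, and so $o'$ is within exponential distance of a ball. After a conjugation, Proposition 2.4 applies to the relators. The solution in $\Gamma^+$ fixes a vertex of the Bass–Serre tree and has non-abelian image. So it is conjugate into $\Gamma$. Hence $h'$ is conjugate to $h$.

(3) To the standard presentation of $\Gamma$, add the generators and relators of $G$ and the programs for the known values. The result is still a presentation of $\Gamma$. So the remaining values satisfy the hypothesis of Proposition 2.4, by Lemma 2.3. They are uniquely determined, and so they are short.

For surfaces, fix one lattice that retracts onto the genus 2 surface group; the reflection construction in Section 5 provides one. The genus $g$ surface group has index $g-1$ in the genus 2 group, and a free group is a retract of a surface group. Retraction, and Reidemeister–Schreier rewriting with polynomially many cosets, take short words to short words. □

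## 3. Surfaces in hyperbolic 3-manifolds

Let $S$ be a $\pi_1$-injective surface in $N$, with $\chi(S)$ polynomial and every component of negative Euler characteristic. Assume that $N-S$ is not a union of $I$-bundles. Let $\mathcal T$ be the Bass–Serre tree. For a vertex or edge $x$ of $\mathcal T$, let $G_x$ be its stabiliser, and let $H_x\subset\mathbb H^3$ be the convex hull of the limit set of $G_x$.

No component of $S$ is a virtual fibre. So each $G_x$ is geometrically finite, of infinite covolume, by theorems of Bonahon, Thurston and Canary (see [6]). It has no free splitting relative to its parabolic subgroups, because $S$ is incompressible. So the components of the frontier $\partial H_x$ are intrinsically hyperbolic planes, and $\partial H_x/G_x$ has area at most $4\pi|\chi(G_x)|$.

The following argument is that of Boyer, Culler, Shalen and Zhang [5].

**Lemma 3.1.** *The fixed set in $\mathcal T$ of a non-abelian subgroup has polynomial diameter.*

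*Proof.* Consider the oriented paths of $j$ edges that have non-abelian stabiliser. Their orbits correspond to the components of an essential subsurface $\Phi_j$ of the two sides of $S$, and their stabilisers are the fundamental groups of these components. For $j=2$ this is the theory of the characteristic submanifold. The general case follows by taking essential intersections of subsurfaces.

Up to isotopy, $\Phi_{j+1}\subset\Phi_j$. So $\Phi_{j+1}=\Phi_j$ for some $j\le C|\chi(S)|$. Suppose that this subsurface is non-empty. Then each path of length $j$ with non-abelian stabiliser extends in both directions without changing the stabiliser. So there is a line whose subpaths of length $j$ all have the same non-abelian stabiliser $G$. Two of these subpaths lie in one orbit. Hence some element that translates $\mathcal T$ normalises $G$. But $G$ is finitely generated and lies in an edge stabiliser, so it is geometrically finite and has finite index in its normaliser. This is a contradiction. □

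**Lemma 3.2.** *There is a vertex $v_0$, and an equivariant map $\pi$ from the set of balls to $\Gamma v_0$, sending the representative balls to $v_0$, with the following properties.*

1. *Adjacent balls have images at polynomial distance.*
2. *If a ball $B$ lies within $O(\log n)$ of $H_x$, then $d(\pi B,x)$ is polynomial.*
3. *Each ball meets $H_x$ for only polynomially many $x$.*

*Proof.* We begin with two observations.

(a) *Each ball meets $\partial H_x$ for only polynomially many $x$.* Indeed, distinct $x$ in one orbit give points of $\partial H_x/G_x$ that are the centres of disjoint embedded discs of radius $\epsilon/4$.

(b) *Let $\alpha$ be a bi-infinite path in $\mathcal B$, each end of which is periodic under an element that translates $\mathcal T$. If the two ends converge to opposite sides of an edge $e$, then $\alpha$ meets $\partial H_e$.* Here we realise $\alpha$ as a broken geodesic. It is proper in $\mathbb H^3/G_e$, and it crosses the plane $\tilde S_e$ dual to $e$ an odd number of times. Take $S$ to be totally geodesic far out in the cusps. Then nearest-point projection gives a homotopy of $\tilde S_e$ into $H_e$, whose trace meets the balls in a set that is bounded modulo $G_e$. The parity is unchanged, and so $\alpha$ meets $H_e$. It also leaves $H_e$, because only finitely many $G_e$-orbits of balls meet $H_e$.

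Apply (a) and (b) to a $g$-periodic path. We find that the translation length of any $g$ on $\mathcal T$ is at most a polynomial times $|g|$.

Let $\Sigma$ be the set of elements that carry some representative ball to a ball meeting a representative ball. It generates $\Gamma$. If the axes or fixed sets of $s,s'\in\Sigma$ are at distance $d>0$, then $ss'$ has translation length at least $2d$. So these distances are polynomial. By the Helly property for subtrees, some vertex $v_0$ is moved a polynomial distance by all of $\Sigma$. The action has no fixed point, and so some product $g_0$ of at most two elements of $\Sigma$ translates $\mathcal T$. Move $v_0$ to the nearest point of its axis. This defines $\pi$ and proves (1).

For (2), suppose first that $B$ is within $O(\log n)$ of $\partial H_x$. By (G2), applied to $\partial H_x/G_x$, two non-commuting elements of $G_x$ move $B$ a distance $O(\log n)$. By (G1) and (1), they move $\pi B$ a polynomial distance. So they fix all but a polynomial length of the segment from $x$ to $\pi B$. Now apply Lemma 3.1.

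In the remaining case, $B$ meets $H_x$. Take a conjugate of $g_0$ whose axis contains $\pi B$, and a path through $B$ that is periodic under it, with polynomial period. Follow this path in a direction in which the axis leads away from $x$. The path eventually leaves $H_x$, and we apply the first case at that point.

For (3), the same periodic path joins $B$, in polynomially many steps, to a ball $B'$ so far away in $\mathcal T$ that no $H_x$ meets both, by (2). Any $H_x$ meeting $B$ has frontier meeting this path. Now apply (a). □

Each $P_i$ is generated by elements that move $v_0$ a polynomial distance. So it has either a fixed vertex or an axis within polynomial distance of $v_0$. Let $\tau\colon P_i\to\mathbb Z$ be the signed translation length. Then
$$0\le d(v_0,pv_0)-|\tau(p)|\le\text{polynomial}\qquad(p\in P_i).\tag{$*$}$$
The values of $\tau$ on the chosen basis are polynomial. For a cusp, this is because the basis is reduced. For a tube, the value on the generator divides all the other values.

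**Lemma 3.3.** *There is a polynomial $k$ with the following property. If $g\ne1$ fixes a path of $2k+1$ edges with middle edge $e$, then $g$ is peripheral in the component of $S$ corresponding to $e$.*

*Proof.* If $g$ has an axis in $\mathbb H^3$ that meets a ball, then the hull of every fixed edge meets that ball. Lemma 3.2(2) then bounds the length of the path.

Otherwise, $g$ lies in the stabiliser $P$ of a thin chart. The hull of every fixed edge meets $U_P$ and is not contained in it. So it meets a ball that meets $U_P$. Hence all the fixed edges lie within polynomial distance of one vertex fixed by $P$, or of the axis of $P$. For large $k$, only the second case is possible, and $e$ lies on this axis. Then $P$ is a cusp group, $\tilde S_e$ enters the cusp, and $g$ is a power of the corresponding boundary curve. □

**Proposition 3.4.** *Suppose that $G_x$ is generated by polynomially many elements $g_1,\dots,g_m$ that are short in $\Gamma$. Then $G_x$ has a presentation of polynomial length with the $g_i$ among its generators.*

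*Proof.* Let $y_0$ be the point of $H_x$ nearest to $o$. By the Margulis lemma, some $g_i$ moves $y_0$ at least $\epsilon$. Then $[o,g_io]$ passes within $C$ of $y_0$, and so $y_0$ is accessible. If $y_0$ lies in no ball, choose $g_j$ not preserving its thin chart; then $[y_0,g_jy_0]$ meets a ball. In either case, there is an accessible point $y\in H_x$ lying in a ball.

Let $\mathcal N_x$ be the nerve of the intersections of the charts with $H_x$. It is simply connected. By Lemma 3.2(3), it has polynomially many $G_x$-orbits of simplices. So it gives a presentation of $G_x$, just as $\mathcal N$ did for $\Gamma$.

Apply Lemma 2.2 to each $[y,g_iy]$. The resulting paths lie in $\mathcal N_x$. The $G_x$-orbit of a subpath is determined by its letters and the $G_x$-orbit of its first ball. So we may replace each word in the program by polynomially many copies, and obtain a program whose letters are $G_x$-orbits of steps.

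It remains to bound the elements of each thin vertex group $A=G_x\cap P$ that occur. Form a graph whose vertices are the $A$-orbits of edges of $\mathcal N_x$ at $U_P$, and whose edges are the steps through $U_P$ that occur in a triangle or in one of these programs. Choose orbit representatives along a spanning forest. Each element of $A$ that occurs is then a sum, around a cycle, of polynomially many elements of $P$ with exponential coordinates.

These elements generate a subgroup $A_0$. The presentation gives a surjection $G_x\to A/A_0$ that kills every $g_i$, and so $A_0=A$. Hence $A$ has a basis in which all these elements have exponential coordinates. Writing out the programs gives the required presentation. □

Now suppose also that $S$ is a subcomplex of a polynomial triangulation. Then $\Gamma$ is the fundamental group of an explicit graph of groups, and by Corollary 2.5(2) we may take all its generators to be short. We call these the *topological generators*. They determine a connected fundamental domain in $\mathcal T$, with edges $e_i$. A *path word* is a closed edge path in the underlying graph, with an element of the vertex group at each visit to a vertex. Call an element *level* if it is short and moves $v_0$ a polynomial distance.

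**Proposition 3.5.** *After conjugating the topological generators by a short element, they are level and the following hold.*

1. *Every level element is given by a path word of polynomial length, whose vertex elements are short in $\Gamma$.*
2. *Every level element has a polynomial program over the standard generators in which every word is level. So does each standard relator, up to equality in $\mathbb F$.*

*Proof.* We first show that if $|s|$ is polynomial, then each edge $e$ between $v_0$ and $sv_0$ is $\gamma e_i$ for some short $\gamma$.

Join $B_0$ to $sB_0$ by a polynomial path. Extend it by periodic rays through the balls $g_0^{\pm j}B_0$ and $sg_0^{\pm j}B_0$, with signs chosen so that the rays converge to opposite sides of $e$. Call the result $\alpha$.

Straighten $\tilde S_e$, sending its vertices to points of $\Gamma o$ and coning its boundary edges to their parabolic fixed points. The parity argument in (b) shows that $\alpha$ meets the straightened surface at some point $z$. The ray from $o$ to the fixed point of a parabolic $u$ stays within $C$ of $[o,uo]$ until it enters the thin chart of $u$. So, since triangles are thin, Lemma 2.2 shows that $\gamma^{-1}z$ is accessible, for some $\gamma$ with $\gamma e_i=e$. By (G3), $\gamma$ is $g_0^{j}\delta$ or $sg_0^{j}\delta$, for some integer $j$ and short $\delta$.

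Short elements move $v_0$ at most an exponential distance. Applying this to the generators of $G_{e_i}$, and using Lemma 3.1, we see that $d(v_0,e_i)$ is exponential. Since $\gamma e_i=e$, it follows that $d(v_0,g_0^jv_0)$ is exponential. So $j$ is exponential and $\gamma$ is short.

In particular, after conjugation by a short element, some $e_i$ is incident to $v_0$. The topological generators are then level.

Any short $g$ is a short word in elements $s$ with $|s|$ polynomial. The segment $[v_0,gv_0]$ is covered by the translates of the segments $[v_0,sv_0]$ by prefixes of this word. So each of its edges is a short translate of some $e_i$. When $g$ is level there are polynomially many such edges. The quotients of successive translating elements give the path word in (1).

For (2), apply (b) and Lemma 3.2(2) to a $g_0$-periodic path. This shows that $B_0$ is joined to $H_{v_0}$ by a polynomial path in $\mathcal B$. The hulls of adjacent vertices intersect. So $o$ is joined to $go$ by a broken geodesic with polynomially many segments, which runs along this path, through the hulls of the vertices of $[v_0,gv_0]$, and back along the translate of the path. The geodesic $[o,go]$ lies within $O(\log n)$ of it. By (G1) and Lemma 3.2, every ball $B$ meeting $[o,go]$ has $d(\pi B,v_0)$ polynomial. Hence every word in the program given by Lemma 2.2 is level.

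Finally, we must expand the letters, and the syllables of the relators. For a level element $(a,b)$ of $P_i$, use repeated doubling through the elements $(\lfloor a/2^j\rfloor,\lfloor b/2^j\rfloor)$. These are level by $(*)$. Cyclic $P_i$ are treated in the same way. □

## 4. Hierarchies of bounded length

The *weight* of a surface in a triangulated 3-manifold is its number of intersections with the edges. When we cut along a normal surface, the regions between parallel normal discs form an $I$-bundle, the *parallelity bundle*. As in [25], we use the dual handle structure to make it a submanifold.

**Lemma 4.1.** *Let $S$ be an incompressible normal surface in an irreducible 3-manifold, of least weight in its isotopy class. Let $W$ be a component of the parallelity bundle whose horizontal boundary contains a loop that is essential in $S$. Then $W$ contains an incompressible vertical annulus, and its fibres are not homotopic into $S$ relative to their endpoints.*

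*Proof.* Some two-sided simple curve in the base of $W$ is essential in the 3-manifold. Let $A$ be the vertical annulus over it, chosen to miss the edges. If the fibres are homotopic into $S$, then $A$ is parallel to an annulus $A'\subset S$, across a solid torus $V$ [34, Lemma 5.3].

If $A'$ met no edge, then neither would $V$. Then $V$ would be a union of fibres with connected horizontal boundary. So it would be the twisted $I$-bundle over a Möbius band, across which $A$ is not parallel to $A'$. Hence $A'$ has positive weight, and replacing it by $A$ reduces the weight of $S$. This is a contradiction. □

Let $X$ be irreducible, with a polynomial triangulation. We call an incompressible normal surface $S\subset X$ *good* if its weight is exponential, its Euler characteristic and number of components are polynomial, and one of the following holds.

* Every component of $S$ is a disc or an annulus.
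* The surface $S$ has least weight in its isotopy class, and the conclusion of Lemma 3.3 holds for its Bass–Serre tree.

**Lemma 4.2.** *If $S$ is good, then there is a polynomial triangulation $X'$ of $X$ in which $S$ is a subcomplex. That the two pairs are homeomorphic has a certificate verifiable in polynomial time. The homeomorphism can be made simplicial by exponential subdivisions. If $S$ is closed, it is the identity on the boundary.*

*Proof.* In the first case, put $U=\emptyset$. In the second, let $U$ be a regular neighbourhood of those normal discs that have at most $k$ parallel copies on one of their sides. There are polynomially many such discs.

We claim that every loop $\beta$ in $S-U$ is trivial or peripheral in $S$. In the first case this is clear. In the second, $\beta$ can be pushed vertically through $k$ sheets of $S$ in each direction. So it fixes a walk of $2k+1$ edges in the tree. If $\beta$ is non-trivial, this walk does not backtrack, by Lemma 4.1. The claim follows.

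The certificate is the normal vector of $S$, together with $k$. Cut along $S$, and regard the parallelity handles that touch $U$ as not belonging to the bundle. Polynomially many handles now lie outside the bundle. The base of the bundle is described by polynomially many pairings between intervals of integers. So the algorithm of Agol, Hass and Thurston [1] determines in polynomial time the topological type of each component, and the way in which it is attached, exactly as in [25, Section 9]. The verifier thus obtains a polynomial triangulation of the cut manifold. The two copies $S_\pm$ of $S$, and the two copies of $U$, are subcomplexes. The same algorithm matches the components and boundary curves of $S_+$ with those of $S_-$.

The verifier checks the claim in $S_+$. Using the classification of surfaces, it then extends the identity of $U$ to a homeomorphism $S_+\to S_-$ that respects orientations and this matching, and that is simplicial after polynomial subdivision. Regluing by this map gives $X'$.

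The chosen gluing differs from the true one by a homeomorphism supported in $S-U$. By the claim, $S-U$ lies in a disjoint union of discs, and of annuli having a boundary curve in $\partial S$. So the difference is isotopic to the identity, by the Alexander trick on the discs and by pushing out along the annuli. Hence $X'\cong X$.

The actual base of the bundle has exponentially many cells. So it can be identified with its abstract model using exponential subdivisions. The isotopies just described increase the number of simplices only polynomially. □

We use the following bounds for an irreducible manifold with a polynomial triangulation. A manifold is *simple* if it has no essential sphere, disc, torus or annulus.

* **(N1)** In a simple manifold, an essential surface of polynomial Euler characteristic and least weight has exponential weight. Indeed, each component is a sum of fundamental surfaces of negative Euler characteristic [28, Section 6.3], these have exponential weight [13], and components of least weight can be made disjoint [18].
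* **(N2)** If the boundary is incompressible, the canonical tori and annuli have a normal representative of exponential weight [29]. If the manifold is also atoroidal and contains an essential annulus, then it contains one of exponential weight [19].
* **(N3)** There is a system of disjoint normal compression discs, of exponential weight, that cuts the manifold into pieces with incompressible boundary [19].

**Proposition 4.3.** *Let $M$ be as in Theorem 1.3. Then one of the following holds.*

1. *$M$ fibres over the circle, with a connected normal fibre of exponential weight and polynomial Euler characteristic.*
2. *$M$ can be cut into balls in seven rounds. In each round, each piece is either left alone, or is retriangulated by Lemma 4.2 and cut along a good essential surface. The first surface does not cut $M$ into $I$-bundles.*

*Proof.* Let $t$ be the number of tetrahedra of $M$.

*Round 1.* Cut along a maximal family $F$ of disjoint, non-parallel, closed incompressible surfaces, each of genus between 2 and $t+1$. It has polynomially many components, by Kneser–Haken finiteness. It is good by (N1) and Lemma 3.3.

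*Round 2.* Let $Y$ be a resulting piece. If it contains an essential annulus, cut along one provided by (N2). Otherwise $Y$ is simple. We claim that it then contains a connected, non-separating, essential surface $S$ with $\chi(S)$ polynomial.

Let $L$ be the link. Its exterior has a triangulation with $O(n)$ tetrahedra, embedded in $S^3$ with boundedly many linear pieces each [13]. Isotope $Y$ into the interior, so that $\partial Y$ is normal and of least weight in this triangulation. Since $Y$ has no essential annulus, Lemma 4.1 shows that the horizontal boundary of the parallelity bundle in $Y$ contains no essential loop. So $H_1(\partial Y)$ is carried by $O(n)$ normal discs. It surjects onto the non-zero group $H_1(S^3-\operatorname{int}Y)$. Hence there is a simple closed polygon $z$, with $O(n)$ edges and lying just outside $Y$, for which $\operatorname{lk}(\cdot,z)$ is non-zero on $H_1(Y)$.

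Linking number with one of the oriented links $z\cup L$ and $z\cup(-L)$ is therefore non-zero on $H_1(Y)$. This link has a diagram with $O(n^2)$ crossings. So it has an incompressible Seifert surface of Thurston complexity $O(n^2)$. Isotope this surface so that it meets $\partial Y$ in curves that are essential in both surfaces. Some component of its intersection with $Y$ is non-separating, and has Euler characteristic at least $-Cn^2$. Compressing and boundary-compressing proves the claim.

Let $DY$ be the double of $Y$ along its boundary components of genus at least 2, or $Y$ itself if there are none. It is hyperbolic. Suppose that the double $DS$ cuts it into $I$-bundles. Retracting to $Y$, we see that $\pi_1S$ is normal in $\pi_1Y$, with infinite, virtually cyclic quotient. So $\chi(Y)=0$. Then $Y=M$, the surface $S$ is a fibre, and conclusion (1) holds by (N1).

Otherwise, Lemma 3.3 applies to $DS$. The tree of $S$ embeds in the tree of $DS$, because of the retraction. So $S$ is good, and we cut along it.

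*Rounds 3, 4 and 5.* Cut along the discs of (N3), then along the canonical annuli, and then along the discs of (N3) again.

After Round 4, each piece is an $I$-bundle, a solid torus, or a component of the guts of the complement of a closed incompressible surface in $M$. By Agol, Storm and Thurston [3, Theorem 9.1], the guts satisfy $|\chi|\le\operatorname{vol}(M)/v_8\le t$, where $v_8=3.66\ldots$ is the volume of the regular ideal octahedron. So after Round 5 each piece is a ball, the product of a closed surface with an interval, or a manifold $Z$ whose boundary components are incompressible and have genus at most $t+1$.

By the maximality of $F$, each component of $\partial Z$ is parallel to a component of $\partial Y$. If $Z$ lies in one of the regions of parallelism, then it is a product. Otherwise, $Y$ is the union of $Z$ and collars. The surface of Round 2 then lies in a collar, which is impossible because it is essential.

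*Rounds 6 and 7.* Cut each product along an essential annulus. Then cut the resulting handlebodies along discs. □

Every piece $X$ that occurs is irreducible and $\pi_1$-injective in $M$. Call a component of $\partial X$ a *cusp torus* if it is a component of $\partial M$. When an essential surface meets a cusp torus, no finite-index subgroup of the torus group fixes a vertex of the Bass–Serre tree. So, by induction, every $\mathbb Z^2$ in $\pi_1X$ is conjugate into a cusp torus of $X$.

## 5. Certifying the fundamental group

A *model* for a triangulated manifold $X$ consists of a group $\Lambda$ and a split injection $\rho\colon\pi_1X\to\Lambda$. The group $\Lambda$ is given as a quotient of a free product of copies of $\mathbb Z$ and $\mathbb Z^2$ by short relators, and $\rho$ is given by short words.

**Proposition 5.1.** *In case (2) of Proposition 4.3, every piece has a model with a certificate verifiable in polynomial time. The group $\Lambda$ is trivial or is a lattice with its standard presentation. For $M$ itself, it is $\pi_1M$.*

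The verifier will confirm only that $\rho$ is a split injection. The fact that $\Lambda$ is a lattice is used only to show that the certificates exist.

*Proof.* We work backwards through the seven rounds. Recognition of the 3-ball lies in NP [15, 32], and so the balls have certified trivial models. Now let $X$ be cut along $S$, with $X'$ as in Lemma 4.2. Suppose that the resulting pieces $X_v$ have certified models $\rho_v\colon\pi_1X_v\to\Lambda_v$.

*Step 1: reflection.* We construct a hyperbolic manifold $N$ containing $X'$, with a retraction $f\colon N\to X'$, so that $f^{-1}(S)$ satisfies the hypotheses of Section 3. If $X=M$, take $N=X'$.

Otherwise, subdivide the components of $\partial X'$ that are not cusp tori. We arrange that their triangulation is flag and has no chordless 4-cycles, and that $\partial S$ meets it in a full subcomplex. A bounded subdivision suffices [31]. Regard the dual 2-cells as mirrors meeting at right angles.

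Label the mirrors by distinct vectors in $(\mathbb Z/2)^c$ with first coordinate 1, where $2^c$ is polynomial. Any three labels are linearly independent. Take one copy of $X'$ for each vector. Glue two copies along a mirror whenever their vectors differ by its label. A component $N$ of the result is an orientable manifold with a polynomial triangulation. Let $f$ be the folding map.

The manifold $N$ is hyperbolic. This is Thurston's reflection trick [20]. A spherical or Euclidean 2-suborbifold of the mirrored manifold would be a sphere, a torus, a disc with at most four corners, or an annulus with no corners. All of these are inessential, by the choice of triangulation and the last paragraph of Section 4.

Each component of $f^{-1}(S)$ has negative Euler characteristic, since each curve of $\partial S$ on the mirrors has at least five corners. In the universal cover of $N$, each component of the preimage of $S$ is tiled by copies of a simply connected lift of a component of $S$. Because $\partial S$ is full, this tiling is the standard one for the Coxeter subgroup generated by the mirrors that the lift meets. It is therefore simply connected [9]. So $f^{-1}(S)$ is $\pi_1$-injective.

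Finally, we may assume that two non-adjacent mirrors lie in one component of $\partial X'-\partial S$. The product of the corresponding reflections has infinite order and fixes a vertex of the tree. No non-trivial power of it fixes an edge, as one sees by retracting the Coxeter group onto the subgroup generated by these two reflections. So $N-f^{-1}(S)$ is not a union of $I$-bundles.

*Step 2: a model for $X'$.* Present $\pi_1X'$ as the fundamental group of a graph of groups, with vertex groups $\pi_1X_v$ and edge groups $\pi_1S_e$. Let $\Pi$ be obtained by replacing each $\pi_1X_v$ by $\Lambda_v$. Thus it has relations
$$t_e^{-1}\rho_v(c)\,t_e=\rho_w(c)\qquad(c\in\pi_1S_e).$$
The natural map $\iota\colon\pi_1X'\to\Pi$ is a split injection, because each $\rho_v$ is. So it suffices to certify homomorphisms
$$\rho'\colon\pi_1X'\to\Gamma,\qquad \psi\colon\Gamma\to\Pi,\qquad\text{with }\psi\rho'=\iota.$$
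We take $\Gamma=\pi_1N$ with its standard presentation. We let $\rho'$ be induced by inclusion, and put $\psi=\iota f_*$. That $\rho'$ is a homomorphism is certified by Corollary 2.5(1).

By Proposition 3.5(2), there is a polynomial program, all of whose words are level, that contains the standard generators, the relators, the commutators of the cusp bases, and the images under $\rho'$ of the generators of $\pi_1X'$. By Proposition 3.5(1), each of its words has a path word of polynomial length with short vertex elements.

Let $a$ be any element of a vertex group of $\Gamma$ that is short in $\Gamma$. Apply Proposition 3.4 to $a$ and the topological generators of this vertex group. Then Corollary 2.5(3) shows that $\rho_vf_*(a)$ is short in $\Lambda_v$. In the same way, if $c$ lies in an edge group and is short in $\Gamma$, then $f_*(c)$ is short in $\pi_1S_e$.

So the certificate can give, for each word of the program, its image under $\psi$ as a polynomial product of letters $t_e^{\pm1}$ and short words in the $\Lambda_v$. It must prove that these images respect the rules of the program, that the relators and commutators map to 1, and that $\psi\rho'=\iota$ on generators.

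Each of these identities is the image of a path word of polynomial length that is trivial in $\Gamma$. By Britton's lemma, this path word reduces to the empty word by polynomially many moves. Each move multiplies two elements of a vertex group, or passes an element of an edge group across its edge. Every element that occurs is the value of a subword of the original path word, and so is short in $\Gamma$. By the previous observation, the image of each move consists of identities between short words in the $\Lambda_v$, and at most one of the displayed relations, with $c$ short. The identities are certified by Corollary 2.5(1).

*Step 3: a model for $X$.* We include the certificate of Lemma 4.2. We also include a certificate that $N$ is irreducible. This exists because $N$ has toroidal or empty boundary and positive first Betti number [25, Theorem 1.6]. The verifier then knows that $X\cong X'$. It also knows that $X'$, being a retract of $N$, is aspherical.

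The homeomorphism of Lemma 4.2 induces an isomorphism $\beta_j\colon\pi_1\partial_jX\to\pi_1\partial_jX'$ for each boundary component. It sends edges to embedded arcs of exponential length, and such arcs are given by short words [11]. So $\beta_j$ is given by short words. That it is a homomorphism can be certified by Corollary 2.5(1), using the embedding of surface groups in a fixed lattice. That it has degree one is checked on first homology.

Consider equations over $\Gamma$, whose unknowns are the images $\rho(x)$ of the generators of $\pi_1X$, and elements $c_j$. The equations are the relators of $\pi_1X$, together with
$$\rho(y)=c_j\,\rho'(\beta_jy)\,c_j^{-1}$$
for the generators $y$ of each $\pi_1\partial_jX$. The homeomorphism gives a solution in words of exponential length. So Proposition 2.4 gives a short solution $\rho$, with a proof that it is a solution.

We claim that any solution is a split injection. Let $r$ be a left inverse of $\rho'$. Since $X'$ is aspherical, $r\rho$ is induced by a map $(X,\partial X)\to(X',\partial X')$ that has degree one on each boundary component. This map has degree one, and so $r\rho$ is surjective. The groups $\pi_1X$ and $\pi_1X'$ are isomorphic and residually finite, hence Hopfian. So $r\rho$ is an isomorphism. □

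## 6. Certifying the hyperbolic structure

We now certify that a standard presentation really comes from a hyperbolic manifold. Let $\delta=2^{-p(n)}$, where $p$ is large compared with all the polynomials so far.

An *atlas* consists of polynomially many abstract charts. These are balls of a common radius, and horoballs or tubes, each with an exactly specified abelian group $P$ of isometries. For each ball, the atlas lists the charts within distance 1, each with a matrix that places it relative to the ball. Inverting these matrices and applying $P$ places balls around each thin chart. All entries are Gaussian rationals with polynomially many digits. The verifier checks that the atlas is connected, and checks the following, to within $\delta$.

* **(A1)** Suppose that a ball and another chart are placed within distance $1/2$ of each other, relative to any chart. Then the second is on the list of the first, with the composite matrix (modulo $P$ if it is thin).
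* **(A2)** The placed charts cover the $1/2$-neighbourhood of each chart, with Lebesgue number $\epsilon/40$.
* **(A3)** The separation properties of Section 2 hold with the constants halved. The thin charts satisfy the bounds used in (G3).
* **(A4)** No double or triple intersection appears or disappears when all the charts are enlarged or shrunk by a fixed inverse polynomial amount.

The verifier then reads off a standard presentation from the nerve. The cover of Section 2, rounded with sufficient accuracy, passes these tests. For (A4), note that the nerve changes only polynomially many times as the charts are enlarged through an interval of length $\epsilon/100$.

**Lemma 6.1.** *The presentation read from an accepted atlas is that of $\pi_1N$, for an oriented finite-volume hyperbolic manifold $N$. The atlas describes a cover of $N$ to within $\delta^{1/3}$.*

*Proof.* We patch the charts together as in the proof of Cheeger's finiteness theorem. Colour them with boundedly many colours, so that nearby charts have different colours and the thin charts come first. Attach them one colour at a time. The matrices give several partial embeddings of a new ball into the manifold built so far. By (A1), these agree to within $C\delta$ in the $C^5$ norm. Average them by a partition of unity, and shrink the charts slightly. By (A2) and (A3), the result is a manifold without boundary, whose transition maps are within $C\delta$ of the listed isometries.

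Averaging the metrics of the charts gives a complete metric $g$ of polynomial volume. It is exactly hyperbolic away from the balls. On the balls, its sectional curvature is within $C\delta$ of $-1$, and the first two derivatives of its curvature are at most $C\delta$.

We now apply the following case of a theorem of Hamenstädt and Jäckel [12, Theorem 2]. Let $d(x)$ denote distance to the thick part of a complete finite-volume 3-manifold, and let $\eta$ be less than a universal constant. Suppose that, at every point $x$, the quantities $|\mathrm{sec}+1|$, $|\nabla R|$ and $|\nabla^2R|$ are at most $\eta e^{-3d(x)}$, and
$$e^{3d(x)/2}\int e^{-3d(x,y)/2}\,|\mathrm{Ric}+2g|^2(y)\,dy\le\eta^2.$$
Then there is a hyperbolic metric within $C\eta^{1/2}$ of $g$ in the $C^2$ norm.

The balls lie within polynomial distance of the thick part. So the hypotheses hold with $\eta$ equal to $\delta$ times an exponential. In the hyperbolic metric, the charts are within $\delta^{1/3}$ of genuine balls, horoballs and tubes, placed as listed. By (A4), the nerve of these convex sets has the same 2-skeleton. So it yields the same presentation. □

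**Lemma 6.2.** *From accepted atlases for $N$ and $N'$, one can list in polynomial time all the isomorphisms $\pi_1N\to\pi_1N'$ up to conjugacy, with their effect on the cusp groups.*

*Proof.* Write $\Gamma$ and $\Gamma'$ for the two groups. By Mostow rigidity, every isomorphism is conjugation by an isometry. By also running the algorithm on the mirror image of $N'$, we may assume that the isometry preserves orientation.

Only polynomially many elements move the centre of a given ball a distance $O(\log n)$. By (G1), they can be listed by a breadth-first search through the balls. By (G2), we find among them non-commuting elements $a,b\in\Gamma$ at $o$. An isometry sends $o$ within distance $C$ of the centre of a ball of $N'$, which we may take to be a representative. So there are polynomially many possibilities for the images $a',b'$ of $a,b$.

The matrices $1,a,b,ab$ form a basis of the $2\times2$ matrices, with determinant $\pm(\operatorname{tr}[a,b]-2)$. The commutator is loxodromic or has trace $-2$. So, by the bound on short geodesics in (A3), the reciprocal of this determinant is at most exponential. Hence each pair $a',b'$, with a choice of signs, determines at most one conjugating isometry $A$. Linear algebra computes it with error at most $\delta^{1/4}$.

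For each standard generator $s$ of $\Gamma$, we test whether $AsA^{-1}$ is within $\delta^{1/5}$ of an element $s'$ of $\Gamma'$. To do this, follow the geodesic from the base point to its image through the atlas. It has polynomial length, and each passage through a thin chart is a nearest-point problem in a lattice of rank at most 2. This also gives a word for $s'$. We run the same test for $A^{-1}$. Every genuine isometry passes both tests.

Conversely, suppose that $A$ passes. The relators and the words $s'$ have polynomially many syllables. Each syllable has exponential coordinates and moves the base point a polynomial distance. So evaluating these words multiplies errors by at most an exponential. Therefore $s\mapsto s'$ sends each relator to an element that moves the base point less than $\epsilon/4$, and such an element is trivial. In the same way, the two homomorphisms are mutually inverse. Finally, the image of each cusp is located by following a geodesic to it, and the coordinates of the images of its generators are found by rounding. □

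*Proof of Theorem 1.3.* The certificate contains an atlas for the hyperbolic structure on $M$. The verifier obtains a hyperbolic manifold $N$ and a standard presentation of $\Gamma=\pi_1N$. The certificate also contains a homomorphism $\rho\colon\pi_1M\to\Gamma$ in short words, with a proof that it is a homomorphism. In the two cases of Proposition 4.3, this comes from Corollary 2.5(2) or from Proposition 5.1. It is an isomorphism in both cases, and we orient $N$ accordingly.

For each boundary torus of $M$, the certificate gives a short element conjugating the images of its generators to specified elements of a cusp group $P_i$. This exists by Lemma 2.2 and (G3), since $[o,uo]$ passes within $C$ of the thin chart of any parabolic $u$. The identities are certified by Corollary 2.5(1). The verifier checks that this gives a bijection between boundary tori and cusps, and orientation-preserving isomorphisms between their groups. Then $\rho$ is induced by a map of degree one, and so it is surjective.

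In case (2) of Proposition 4.3, injectivity is certified by Proposition 5.1.

In case (1), the certificate contains the normal fibre $S$, and a certificate that its complement is a product sutured manifold [25, Theorem 12.1]. So the dual class $\phi\colon\pi_1M\to\mathbb Z$ has free kernel, of rank $r=1-\chi(S)$. The certificate also gives a surjection
$$\Gamma\to(\mathbb Z/2)^r\rtimes\mathbb Z$$
whose composite with $\rho$ and the projection to $\mathbb Z$ is $\phi$. Such a surjection comes from the action of the monodromy on $H_1(S;\mathbb Z/2)$, and it is checked by linear algebra. Now $\rho(\ker\phi)$ is the kernel of $\Gamma\to\mathbb Z$. It is free, by Stallings' fibration theorem. It is generated by $r$ elements and surjects onto $(\mathbb Z/2)^r$, and so it has rank $r$. Since free groups are Hopfian, $\rho$ is injective.

So, for any accepted certificate, $\rho$ is an isomorphism that respects the peripheral structure. The manifold $M$ is then irreducible, and $\rho$ is induced by an orientation-preserving homeomorphism [34]. The last claim of the theorem follows from Lemma 6.2. □

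## 7. The equivalence problem

*Proof of Theorem 1.1.* We describe a certificate for each of the two links. We then show that, given any accepted pair of certificates, equivalence can be decided in deterministic polynomial time. The same pair therefore certifies whichever answer is correct.

*The certificate.* It first partitions the link into non-split sublinks. That the link splits in this way is certified by a sequence of normal spheres [13]. The decomposition is unique, and so it suffices to compare non-split links. The unknot is certified as in [13].

Let $E$ be the exterior of any other non-split link. Its JSJ tori, taken with least weight, have exponential weight by (N2). No non-trivial element fixes a path of three edges in their tree. Indeed, distinct peripheral subgroups of a hyperbolic piece intersect trivially, those of a Seifert piece intersect in the fibre subgroup, and adjacent Seifert pieces have different fibres. So the JSJ tori are good. Lemma 4.2 gives a certified polynomial triangulation of $E$ in which they, and the meridians, are subcomplexes.

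Each hyperbolic piece is given the certificate of Theorem 1.3.

Each Seifert piece $X$ has planar base, because it embeds in $S^3$. It contains a system of normal vertical annuli, of exponential weight, that cuts it into solid tori [16]. The certificate contains these annuli, and certificates for the solid tori [15]. The verifier applies Lemma 4.2, and checks that the annuli are $\pi_1$-injective in the solid tori. This exhibits a Seifert fibration. Homology then gives the fibre slope on each boundary torus, and the invariants in $\mathbb Q/\mathbb Z$ of the singular fibres.

If $E$ is $T^2\times I$, then the link is the Hopf link, and is determined by its linking number. Otherwise, the verifier checks that each Seifert piece has hyperbolic base orbifold, and that adjacent Seifert pieces have different fibre slopes. It then knows that $E$ is irreducible and that the given tori are its JSJ tori.

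*The comparison.* Each JSJ torus or boundary torus separates $S^3$. It has two *preferred slopes*, one null-homologous on each side. They form a basis, and are computed by linear algebra. Any equivalence of links can be isotoped to respect the JSJ tori, and it then respects the preferred slopes. So, between two given tori with given sides, it induces one of just two maps on homology, which differ by a sign. We call these maps *admissible*. Conversely, suppose that we have orientation-preserving homeomorphisms between the pieces of $E$ and $E'$, whose boundary maps are admissible and agree. They glue together to give a homeomorphism that preserves meridians, and hence an equivalence of links.

For hyperbolic pieces, Theorem 1.3 lists the possible boundary maps.

For a Seifert piece $X$, orient the fibres $h_j$ on the boundary tori so that they represent the same class $h$ in $H_1(X;\mathbb Q)$. This class is non-zero. Declare each preferred basis to be orthonormal. Let $s_j$ be the rational class that is orthogonal to $h_j$ and has intersection number 1 with it. Define the Euler number $e$ by $\sum s_j=eh$. By the classification of Seifert fibred spaces, a family of admissible maps on the boundary tori extends to an orientation-preserving homeomorphism $X\to X'$ if and only if

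* the invariants of the singular fibres agree, and $e=e'$; and
* each $h_j$ is sent to the corresponding fibre, with a sign that is independent of $j$.

Fix a boundary torus of $E$, and try each boundary torus of $E'$ as its image. This makes both JSJ trees into rooted trees. Work from the leaves towards the roots. For each pair of tori, and each of the two admissible maps between them, decide whether the map extends over everything beyond those tori. At a leaf, impose any conditions on the orientations or order of the link components. At a hyperbolic piece, run through the polynomial list of boundary maps. At a Seifert piece, the given map fixes the sign, and what remains is a bipartite matching problem between the other boundary tori. All of this takes polynomial time. □

## 8. Conclusion

The sublink problem is NP-hard [24], whereas the equivalence problem is not, unless NP = co-NP. Any evidence for the hardness of link equivalence must therefore come from a problem in NP ∩ co-NP.

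The proof also suggests why the reduction from graph isomorphism in [24] has no evident analogue for links. That reduction encodes a graph in a JSJ decomposition. The JSJ decomposition of a link exterior is a tree, and once its pieces and their geometry are known, two links can be compared in deterministic polynomial time. Whatever difficulty remains lies in finding this structure from a diagram.
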